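\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{constraint}[thm]{Constraint}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\A}{\mathcal{A}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

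\begin{document}

\title{Baumslag--Solitar groups, Hamiltonian diffeomorphisms of projective spaces and persistence modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Hamiltonian diffeomorphism of $\CP^n$ which is symplectically conjugate to its $m$-th power, $|m|\geq 2$, has finite order. No assumption is made on its fixed points. It follows that the solvable Baumslag--Solitar groups $BS(1,m)$, $|m|\ge 2$, do not embed into $\Ham(\CP^n)$, and that every Hamiltonian action of $SL_r(\Z[1/m])$, $r\geq 2$, on a projective space of any dimension factors through a finite group. The proof uses the cyclic symmetry of the Floer persistence module of an iterated map, together with the finiteness of the total length of the bars of a smooth Hamiltonian diffeomorphism.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

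The subject of this paper is the question whether a Hamiltonian diffeomorphism of infinite order can be conjugate to a proper power of itself. For closed manifolds with $\pi_2=0$, Polterovich \cite{P} showed in 2002 that it cannot. His argument depends on the symplectic action being real valued, and it breaks down in the presence of spheres. We answer the question for complex projective spaces of all dimensions, and deduce restrictions on Hamiltonian actions of $S$-arithmetic groups.

The method comes from the work of Polterovich and Shelukhin \cite{PS}. They observed that the filtered Floer homology of a power $\phi^k$ is a persistence module with a $\Z_k$-symmetry, given by the rotation of loops, and that this symmetry constrains the multiplicities in its barcode. They used it to show that certain diffeomorphisms are far from having roots. A diffeomorphism conjugate to its own power has an infinite tower of roots, and we use the symmetry to show that these roots behave like rotations.

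\subsection{Diffeomorphisms conjugate to their powers}

We equip $\CP^n$ with the Fubini--Study form, scaled so that a line has area $1$. All diffeomorphisms are $C^\infty$-smooth. Throughout the paper
\[
D:=\operatorname{lcm}(1,2,\dots,n+1).
\]

\begin{thm}\label{thm-main}
Let $a\in\Ham(\CP^n)$ and $b\in\Symp(\CP^n)$ satisfy $bab^{-1}=a^m$, where $m\geq 2$ is an integer. Then
\[
a^N=\id,\qquad N=D\,(m^D-1).
\]
\end{thm}

For $m\leq -2$ one applies the theorem to $b^2$ and $m^2$. Hence the Baumslag--Solitar group
\[
BS(1,m)=\langle a,b\mid bab^{-1}=a^m\rangle,\qquad |m|\geq 2,
\]
is not a subgroup of $\Ham(\CP^n)$. Finite order is the best possible conclusion: the rotation of $\CP^1$ of order three is conjugate to its square. The symplectic hypothesis is needed as well, since $BS(1,m)$ acts faithfully on $\CP^n$ by projective transformations.

\subsection{Hamiltonian actions of discrete groups}

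Theorem \ref{thm-main} gives the following result in the direction of the Zimmer program. Note that the rank of the group and the dimension of the manifold are unrelated.

\begin{cor}\label{cor-arith}
Let $r\geq2$ and $m\geq 2$, and let $\Gamma$ be a subgroup of finite index in $SL_r(\Z[1/m])$. For every $n$, every homomorphism $\Gamma\to\Ham(\CP^n)$ has finite image.
\end{cor}

\begin{cor}\label{cor-trivial}
Every homomorphism of abstract groups $G\to\Ham(\CP^n)$ is trivial in each of the following cases:
\begin{enumerate}
\item[(i)] $G=SL_r(\Bbbk)$, where $r\geq 2$ and $\Bbbk$ is a field of characteristic zero;
\item[(ii)] $G$ is a connected non-compact simple Lie group;
\item[(iii)] $G$ is Higman's group $\langle a_i,\ i\in\Z_4\mid a_{i+1}a_ia_{i+1}^{-1}=a_i^2\rangle$.
\end{enumerate}
\end{cor}

For smooth Lie group actions, (ii) is a theorem of Delzant, valid on all closed symplectic manifolds (see \cite{PR}). Here no continuity is assumed.

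\subsection{Robustness in Hofer's metric}

Write $d$ for Hofer's metric. When the exponent is a prime power, the conjugacy in Theorem \ref{thm-main} may be replaced by an approximate one.

\begin{thm}\label{thm-robust}
Let $m>1$ be a power of a prime, and let $\phi\in\Ham(\CP^n)$ have infinite order. Then
\[
\inf_{g\in\Symp(\CP^n)} d(g\phi g^{-1},\phi^m)>0 .
\]
\end{thm}

A part of this statement holds on every closed monotone symplectic manifold, see Theorem \ref{thm-monotone}.

\subsection{Earlier work}

The closest result is that of Polterovich \cite[Section 1.6]{P}: if $M$ is closed and $\pi_2(M)=0$, then $bab^{-1}=a^m$ with $|m|\ge 2$ forces $a=\id$ in $\Ham(M)$. The same paper treats non-uniform lattices of higher rank acting on tori and on symplectically hyperbolic manifolds; see also Gal and K\k{e}dra \cite{GK}. For $n=1$, the finiteness of the order in Theorem \ref{thm-main} can be deduced from the work of Franks and Handel \cite{FH} on distortion elements, which is two-dimensional in nature. To our knowledge the cases $n\geq 2$ were open.

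Two other approaches restrict group actions in higher dimensions. The results of Brown, Fisher and Hurtado \cite{BFH} apply to smooth actions, but require the dimension of the manifold to be small compared with the rank. Charles and Polterovich \cite{CP} use quantization to treat certain groups which are not approximable by matrices in Schatten norms. The groups in Theorem \ref{thm-main} and Corollary \ref{cor-arith} are residually finite, so that method does not apply to them.

On the Floer-theoretic side, the loop rotation of \cite{PS} was combined with the equivariant pair-of-pants product of Seidel \cite{Se-pants} and Shelukhin--Zhao \cite{SZ} in Shelukhin's work on the Hofer--Zehnder conjecture \cite{Sh}. We use one inequality from that paper, stated as Theorem \ref{thm-smith}. Atallah and Shelukhin \cite{AS}, and recently Bai, Shelukhin, Wilkins and Xu \cite{BSWX}, applied this circle of ideas to Hamiltonian diffeomorphisms of finite order and to pseudo-rotations. In those situations the fixed point sets are finite or are submanifolds. In ours they are arbitrary closed sets.

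\subsection{Constraints on maps conjugate to a power}\label{subsec-constraints}

A fixed point of $\phi\in\Ham(\CP^n)$ has an action in $\R/\Z$, and the difference of the actions of two fixed points depends only on $\phi$. It is multiplied by $m$ when $\phi$ is replaced by $\phi^m$. This gives an elementary observation.

\begin{constraint}\label{constraint}
Suppose that $\phi$ is symplectically conjugate to $\phi^m$, $m\geq2$, and that $\Fix(\phi)$ is finite. Then $\Fix(\phi^m)=\Fix(\phi)$, and all action differences are rational.
\end{constraint}

Indeed, $\Fix(\phi)\subset\Fix(\phi^m)$ and the two sets have the same cardinality. The action differences form a finite subset of $\R/\Z$ which multiplication by $m$ maps into itself.

Both conclusions are lost when $\Fix(\phi)$ is infinite. There is no cardinality to compare, and the circle has many infinite closed nowhere dense subsets that are invariant under multiplication by $m$. We therefore replace the number of fixed points and the set of their actions by two invariants of the barcode.

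\subsection{Total persistence and the phase spectrum}

The first invariant is the \emph{total persistence} $\beta(\phi)$, the sum of the lengths of the finite bars. For a degenerate $\phi$ there may be infinitely many of them. We show that the $i$-th longest bar of a smooth Hamiltonian diffeomorphism has length $O(i^{-2})$. Hence $\beta$ is finite and depends continuously on the Hamiltonian in the $C^\infty$-topology. This allows us to extend Shelukhin's inequality $\beta(\phi^p)\geq p\,\beta(\phi)$, for coefficients in $\F_p$, to all $\phi$. In particular, roots of order $p^j$ of a given map have total persistence $O(p^{-j})$.

The second invariant is the \emph{phase spectrum}: the $n+1$ starting points of the infinite bars, viewed in $\R/\Z$. For a unitary transformation these are the arguments of the eigenvalues, and they get multiplied by $k$ under the $k$-th iteration. For a general $\phi$ this rule fails. Counting orbits of the loop rotation, we show that for $\phi^D$ it holds up to an error controlled by total persistence.

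Now let $a$ be as in Theorem \ref{thm-main}, let $p$ be a prime dividing $m$, and let $\phi$ be the $p^j$-th root of $a$ provided by the relation. The phase spectrum of $\phi^D$ is almost invariant under multiplication by $m$, hence almost rational. Consequently the spectral norm of $\phi^N$ is $O(p^{-j})$. This makes the family of roots of $a^N$ Lipschitz in the spectral norm, like a flow. But conjugation by $b$ rescales the time of this flow and preserves the norm, so the flow is trivial.

\medskip
\noindent{\sc Organization of the paper:} Section \ref{sec-floer} collects the facts about Floer barcodes that we use. Section \ref{sec-rotation} contains two consequences of the loop rotation symmetry for non-degenerate maps. In Section \ref{sec-invariants} we study total persistence and the phase spectrum of arbitrary maps. The main results are proved in Section \ref{sec-proofs}. Section \ref{sec-discussion} discusses other manifolds and the questions that remain open.

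\section{Floer homology and barcodes}\label{sec-floer}

Everything in this section is known. We fix a prime $p$ and take coefficients in $\F_p$.

\subsection{Monotone manifolds}\label{subsec-monotone}

Let $(M^{2n},\om)$ be a closed connected symplectic manifold which is monotone, that is, $[\om]=\kappa c_1$ on $\pi_2(M)$ with $\kappa>0$. A Hamiltonian $H:S^1\times M\to\R$ defines a vector field by $\iota_{X_H}\om=-dH_t$, with time-one map $\phi_H$. The Hamiltonian $H^{(k)}(t,x)=kH(kt,x)$ generates $\phi_H^k$. We call $H$, or $\phi_H$, non-degenerate if all fixed points of $\phi_H$ are non-degenerate. Every Hamiltonian is a $C^\infty$-limit of Hamiltonians all of whose iterates are non-degenerate.

A contractible $1$-periodic orbit $x$ with a capping disc $w$ has action
\[
\A_H(x,w)=\int_0^1H_t(x(t))\,dt-\int_w\om .
\]
Two cappings with equal areas are identified. For non-degenerate $H$ we grade the capped orbits by the Conley--Zehnder index $\mu$, normalized to equal $n$ at a non-degenerate maximum of a $C^2$-small function. Attaching a sphere $S$ to the capping lowers the action by $\om(S)$ and the index by $2c_1(S)$. For the corresponding fixed point,
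\begin{equation}\label{eq-parity}
(-1)^{\mu-n}=\sign\det(1-D_x\phi_H).
\end{equation}

In each degree $r$ there are finitely many capped orbits, and the groups $HF_r^{(-\infty,t)}(H)$, $t\in\R$, form a persistence module. Its barcode consists of finitely many finite bars and infinite rays. Recapping shifts the barcode in degree and in action. Choose one finite bar from each recapping class, list the lengths in decreasing order, and continue the list by zeros:
\[
\ell_1(H)\geq\ell_2(H)\geq\dots\geq0 .
\]
We use the following properties, see \cite{PS,U,UZ} and \cite{Sh}.

\begin{enumerate}
\item[(B1)] The capped orbits of index $r$ are in an action-preserving bijection with the left endpoints of the bars of degree $r$ together with the right endpoints of the finite bars of degree $r-1$. In particular, $\ell_i(H)=0$ for $i>\#\Fix(\phi_H)$.
\item[(B2)] The number $\ell_i(H)$ depends only on $\phi_H$, is invariant under conjugation by $\Symp(M)$, and satisfies $|\ell_i(\phi)-\ell_i(\psi)|\leq 2d(\phi,\psi)$.
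\end{enumerate}

By continuity, each $\ell_i$ extends to all of $\Ham(M)$, and (B2) remains true.

\begin{df}
The \emph{total persistence} of $\phi\in\Ham(M)$ is
\[
\beta(\phi)=\sum_{i\geq1}\ell_i(\phi)\in[0,\infty].
\]
\end{df}

\subsection{Projective spaces}\label{subsec-cpn}

Let $M=\CP^n$. Then $HF_r(H)$ is one-dimensional for $r\equiv n\pmod 2$ and zero otherwise. So there is exactly one infinite bar in each degree $2j-n$, $j\in\Z$, and there are no others. Denote its left endpoint by $c_j(H)$. These are the spectral invariants; $c_0$ and $c_n$ correspond to the point class and the fundamental class. They have the following properties, see \cite{EP,GG,Se-loops} and \cite[Section 12.4]{MS}.

\begin{enumerate}
\item[(S1)] $|c_j(H)-c_j(H')|\leq\int_0^1\max|H_t-H'_t|\,dt$, so that $c_j$ extends to all Hamiltonians. Moreover, $c_j(H+t)=c_j(H)+t$ for $t\in\R$, and $c_j(H\circ g^{-1})=c_j(H)$ for $g\in\Symp(\CP^n)$.
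\item[(S2)] $c_j\leq c_{j+1}$ and $c_{j+n+1}=c_j+1$.
\item[(S3)] If $\phi_H=\phi_{H'}$, there are $I\in\Z$ and $t\in\R$ such that $c_j(H')=c_{j+I}(H)+t$ for all $j$. For a given $H$, every $I\in\Z$ occurs for some $H'$.
\item[(S4)] The \emph{spectral norm}
\[
\gamma(\phi)=\inf\{c_n(H)-c_0(H):\ \phi_H=\phi\}
\]
satisfies $\gamma(\phi\psi)\leq\gamma(\phi)+\gamma(\psi)$ and $\gamma(\phi^{-1})=\gamma(\phi)$. It is invariant under conjugation by $\Symp(\CP^n)$, and it vanishes only at $\id$ \cite{Oh}.
\end{enumerate}

In (S2) the inequality comes from the cap product with the hyperplane class, and the equality from recapping. Property (S3) comes from the action of loops in $\Ham(\CP^n)$ on the Floer complex. Every $I$ occurs because the loop $[z_0:e^{2\pi it}z_1:z_2:\dots:z_n]$ has Maslov index $1$ at $[1:0:\dots:0]$. The formula in (S4) agrees with the usual definition of $\gamma$ by Poincar\'e duality \cite[Lemma 2.2]{EP}.

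\begin{df}
The \emph{phase spectrum} of $H$ is the multiset
\[
\sigma(H)=\{c_0(H),\dots,c_n(H)\}\subset\R/\Z .
\]
\end{df}

We also regard $\sigma(H)$ as a positive integer-valued measure of mass $n+1$. By (S1)--(S3), up to a rotation of the circle it depends only on the conjugacy class of $\phi_H$ under $\Symp(\CP^n)$.

Let $\|s\|$ denote the distance from $s\in\R/\Z$ to $0$. For multisets $\sigma=\{s_i\}$ and $\sigma'=\{s_i'\}$ with $n+1$ elements put
\[
\dist(\sigma,\sigma')=\min_\pi\max_i\|s_i-s'_{\pi(i)}\|,
\]
where $\pi$ runs over all permutations. This is a metric. We write $k_*$ for the push-forward of multisets and measures under $s\mapsto ks$. Clearly $\dist(k_*\sigma,k_*\sigma')\leq k\dist(\sigma,\sigma')$.

The next observation underlies the results of Ginzburg and G\"urel \cite{GG} on pseudo-rotations.

\begin{lma}\label{lma-arc}
If $\sigma(H)$ lies within distance $\delta$ of $0\in\R/\Z$, then $\gamma(\phi_H)\leq2\delta$.
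\end{lma}

\begin{proof}
By (S2) we always have $\gamma\leq1$, so assume that $2\delta<1$. Again by (S2), the sequence $(c_j(H))_{j\in\Z}$ lists the preimage of $\sigma(H)$ in $\R$ in non-decreasing order. Hence $[-\delta,\delta]$ contains $n+1$ consecutive terms $c_I(H),\dots,c_{I+n}(H)$. By (S3), $\phi_H$ is generated by some $H'$ with $c_n(H')-c_0(H')=c_{I+n}(H)-c_I(H)\leq2\delta$.
\end{proof}

\section{Loop rotation}\label{sec-rotation}

The action functional of $H^{(k)}$ is invariant under the rotation of loops $z(t)\mapsto z(t+1/k)$. On the fixed points of $\phi_H^k$ this rotation acts as $x\mapsto\phi_H(x)$, see \cite{PS}. We need two consequences of this symmetry.

\subsection{The Smith inequality}

The first consequence concerns the finite bars. It is obtained from the rotation of order $p$ by Smith theory, and is the only place where the characteristic of the field matters.

\begin{thm}[Shelukhin {\cite[Theorem D]{Sh}}]\label{thm-smith}
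Let $M$ be closed and monotone, let $\phi\in\Ham(M)$, and suppose that $\phi^p$ is non-degenerate. Then, with coefficients in $\F_p$,
\[
\beta(\phi^p)\geq p\,\beta(\phi).
\]
\end{thm}

Shelukhin assumes only that $\phi^p$ has finitely many fixed points. For $\CP^n$, Allais \cite{Al} gave another proof using generating functions.

\subsection{A congruence for multiplicities}

The second consequence is elementary, and we apply it to the infinite bars. Let $M=\CP^n$, so that every fixed point $x$ of $\phi_H$ has an action $\A_H(x)\in\R/\Z$. For non-degenerate $H$ define an integer-valued measure on the circle by
\[
\nu(H)=\sum_{x\in\Fix(\phi_H)}\sign\det(1-D_x\phi_H)\;\delta_{\A_H(x)} .
\]
By (B1) and \eqref{eq-parity}, the two ends of a finite bar contribute with opposite signs, while each infinite bar contributes with the sign $+$. Therefore
\begin{equation}\label{eq-nu}
\nu(H)=\sigma(H)+\sum_{(x,y]}\pm(\delta_x-\delta_y),
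\end{equation}
where the sum runs over the recapping classes of finite bars, and $x,y$ are reduced modulo $1$.

The following lemma refines Dold's congruences \cite{Do} by the action. It is a version of the divisibility of multiplicities in \cite{PS}.

\begin{lma}\label{lma-dold}
Let $q$ be a prime, let $l\geq1$, and let $q^v$ be the highest power of $q$ dividing $l$. If $H^{(ql)}$ is non-degenerate, then all coefficients of
\[
\nu(H^{(ql)})-q_*\nu(H^{(l)})
\]
are divisible by $q^{v+1}$.
\end{lma}

\begin{proof}
Put $\phi=\phi_H$ and $\iota_k(x)=\sign\det(1-D_x\phi^k)$ for $x\in\Fix(\phi^k)$. Both $\iota_k$ and $\A_{H^{(k)}}$ are constant along the orbits of $\phi$. We examine the contribution of a single orbit in $\Fix(\phi^{ql})$. Let $x$ be one of its points and $e$ its cardinality, so that $e\mid ql$.

Suppose that $e\nmid l$. Then $q^{v+1}\mid e$, and the orbit contributes $\pm e$ times a point mass.

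Suppose that $e\mid l$. Then $\A_{H^{(ql)}}(x)=q\A_{H^{(l)}}(x)$, and the orbit contributes $e\,(\iota_{ql}(x)-\iota_l(x))$ times a point mass. Put $T=D_x\phi^l$. There are three cases.
\begin{itemize}
\item If $q$ is odd, then $\det(1-T^q)/\det(1-T)$ is the product of $\det(1-\zeta T)$ over the $q$-th roots of unity $\zeta\neq1$. The factors come in complex conjugate pairs, so $\iota_{ql}(x)=\iota_l(x)$.
\item If $q=2$ and $l/e$ is even, then $T=S^2$ with $S=D_x\phi^{l/2}$. Thus $\det(1+T)=|\det(1+iS)|^2$, and again $\iota_{2l}(x)=\iota_l(x)$.
\item If $q=2$ and $l/e$ is odd, then $2^v\mid e$, while $\iota_{2l}(x)-\iota_l(x)$ is even.
\end{itemize}
In every case the contribution is divisible by $q^{v+1}$.
\end{proof}

\section{Invariants}\label{sec-invariants}

\subsection{Finiteness of total persistence}\label{subsec-finite}

In this subsection $M^{2n}$ is any closed monotone symplectic manifold. We define $C^k$-norms of maps $M\to M$ using a fixed embedding of $M$ into a Euclidean space.

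\begin{thm}\label{thm-decay}
For every $E>0$ there are $C$ and $i_0$ such that
\[
\ell_i(\phi)\leq C\,i^{-2}
\]
for all $i\geq i_0$ and all $\phi\in\Ham(M)$ with $\|\phi\|_{C^{4n-1}}\leq E$.
\end{thm}

For sublevel sets of functions, estimates of this kind go back to Yomdin \cite{Y} and were developed for barcodes in \cite{BPPPSS}. Our proof combines Yomdin's polynomial approximation with averaging over a family of perturbations, as in the work of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. We start with a lemma from calculus.

\begin{lma}\label{lma-poly}
Let $\Omega\subset\R^k$ be the closed ball of radius $C_0$ about the origin. Let $\Psi=P+R:\Omega\to\R^k$, where $P$ is a polynomial map of degree at most $r$, $r\geq1$, and $\|R\|_{C^1}\leq C_0$. Then
\[
\int_{[-1,1]^k}\#\Psi^{-1}(s)\,ds\leq C(k,r,C_0).
\]
\end{lma}

The point is that the bound does not depend on the coefficients of $P$.

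\begin{proof}
Put $X=\Psi^{-1}([-1,1]^k)$. By the area formula the integral equals $\int_X|\det D\Psi|$. Expanding $\det(DP+DR)$, we bound $|\det D\Psi|$ by a constant times the sum of the absolute values of all minors of $DP$, including the empty minor $1$.

The minor with rows $I$ and columns $J$ is, up to sign, the Jacobian of the polynomial map
\[
Q(\xi)=\big((P_i(\xi))_{i\in I},\,(\xi_j)_{j\notin J}\big)\in\R^k .
\]
On $X$ we have $|P_i|\leq1+C_0$, so $Q(X)$ lies in a fixed cube. By B\'ezout's theorem, each point has at most $r^k$ preimages at which $DQ$ is invertible. A second application of the area formula bounds $\int_X|\det DQ|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-decay}]
Let $h>0$ be small and put $\eps=h^{4n}$. We will find a non-degenerate $\psi\in\Ham(M)$ with
\begin{equation}\label{eq-goal}
d(\phi,\psi)\leq C\eps,\qquad \#\Fix(\psi)\leq Ch^{-2n}.
\end{equation}
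Here and below, the constants $C$ and the required smallness of $h$ depend only on $M$, on $E$, and on auxiliary choices made on $M$. By (B1) and (B2), \eqref{eq-goal} gives $\ell_i(\phi)\leq 2Ch^{4n}$ for $i>Ch^{-2n}$. Taking $h^{2n}=2C/i$ then proves the theorem.

\medskip\noindent{\sc Step 1: A family of perturbations.}
Fix a symplectomorphism $W$ from a neighborhood of the diagonal in $(M\times M,(-\om)\oplus\om)$ onto a neighborhood of the zero section in $T^*M$, with $W(z,z)=(z,0)$. If $G:M\to\R$ is $C^2$-small, then $W^{-1}(\operatorname{graph}dG)$ is the graph of a Hamiltonian diffeomorphism $g$, and
\begin{equation}\label{eq-HJ}
d(\id,g)\leq\max G-\min G .
\end{equation}
Indeed, by the Hamilton--Jacobi equation, the Hamiltonian generating the path that corresponds to $\{tG\}_{t\in[0,1]}$ has at each time the same oscillation as $G$, see \cite{BP}.

Fix a finite atlas of $M$. Choose points $x_1,\dots,x_K$ with $K\leq Ch^{-2n}$, and for each $x_i$ a chart containing a ball of a fixed size about it. We require that the open coordinate balls $B_i$ of radius $h$ about the $x_i$ cover $M$, and that each point of $M$ lies in at most $C$ of the doubled balls. A maximal $ch$-separated set, for a small constant $c>0$, has these properties.

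Let $\chi:\R^{2n}\to[0,1]$ be a smooth function which equals $1$ on the unit ball and is supported in the ball of radius $2$. For $s=(s_1,\dots,s_K)$ with $s_i\in[-1,1]^{2n}$, put
\[
G_s(x)=\eps\sum_{i=1}^K\chi\Big(\frac{x-x_i}{h}\Big)\Big\langle s_i,\frac{x-x_i}{h}\Big\rangle ,
\]
where the $i$-th term is written in the $i$-th chart. Then
\begin{equation}\label{eq-Gbound}
\|G_s\|_{C^j}\leq C\eps h^{-j},\qquad j=0,1,2 .
\end{equation}
Since $\eps h^{-2}\to0$ as $h\to0$, the function $G_s$ defines a Hamiltonian diffeomorphism $g_s$. Set $\psi_s=g_s^{-1}\phi$. By \eqref{eq-HJ}, $d(\phi,\psi_s)\leq C\eps$ for every $s$.

\medskip\noindent{\sc Step 2: The fixed point equation.}
Write $W(z,\phi(z))=(x(z),y(z))$ wherever the left side is defined, with $y(z)\in T^*_{x(z)}M$. A point $z$ is fixed by $\psi_s$ if and only if this expression is defined and
\begin{equation}\label{eq-fixed}
y(z)=dG_s(x(z)).
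\end{equation}
The fixed point is non-degenerate if and only if the graphs of $\phi$ and $g_s$ meet transversely there. Let $n_i(s)$ be the number of solutions of \eqref{eq-fixed} with $x(z)\in B_i$. Then $\#\Fix(\psi_s)\leq\sum_in_i(s)$.

Fix an index $i$ for which $n_i$ is not identically zero. At a solution we have $|y(z)|\leq C\eps/h\leq Ch$, so both $z$ and $\phi(z)$ lie within distance $Ch$ of $x(z)$. Hence every solution counted by $n_i(s)$, for any $s$, can be written in the $i$-th chart as $z=x_i+h\xi$, with $\xi$ in the interior of a ball $\Omega$ of bounded radius. There is at least one such solution and $\phi$ is Lipschitz, so $\phi$ maps all of $x_i+h\Omega$ to within distance $Ch$ of $x_i$. Consequently $x(z)$ and $y(z)$ are defined on $x_i+h\Omega$. In the cotangent coordinates of the $i$-th chart, their derivatives with respect to $z$ of order at most $4n-1$ are bounded by $C$.

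Let $s'$ be obtained from $s$ by replacing $s_i$ with $0$. On $B_i$ we have $dG_s=dG_{s'}+(\eps/h)s_i$. Thus, when $x(z)\in B_i$, equation \eqref{eq-fixed} takes the form
\[
\Psi(\xi)=s_i,\qquad\text{where}\quad
\Psi(\xi)=\frac h\eps\Big(y(z)-dG_{s'}(x(z))\Big),\quad z=x_i+h\xi .
\]
The map $\Psi:\Omega\to\R^{2n}$ does not depend on $s_i$.

\medskip\noindent{\sc Step 3: Averaging.}
By Taylor's formula, $\xi\mapsto y(x_i+h\xi)$ is the sum of a polynomial map of degree at most $4n-2$ and a remainder whose $C^1$-norm on $\Omega$ is at most $Ch^{4n-1}=C\eps/h$. The derivative of $x(x_i+h\xi)$ in $\xi$ is bounded by $Ch$. So by \eqref{eq-Gbound}, the map $\xi\mapsto dG_{s'}(x(x_i+h\xi))$ also has $C^1$-norm at most $C\eps/h$. Therefore $\Psi$ satisfies the hypotheses of Lemma \ref{lma-poly} with uniform constants.

Integrating first over $s_i$ and then over the other parameters, we see that the mean value of $n_i(s)$ is at most $C$. Hence the mean value of $\sum_in_i(s)$ is at most $Ch^{-2n}$.

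By the theorems of Sard and Fubini, for almost every $s$ the point $s_i$ is a regular value of the corresponding $\Psi$ for every $i$. For these $s$, the map $\psi_s$ is non-degenerate. One of them satisfies \eqref{eq-goal}.
\end{proof}

\begin{cor}\label{cor-beta}
Let $M$ be closed and monotone.
\begin{enumerate}
\item[(i)] $\beta(\phi)<\infty$ for every $\phi\in\Ham(M)$.
\item[(ii)] If $H_j\to H$ in the $C^\infty$-topology, then $\beta(\phi_{H_j}^k)\to\beta(\phi_H^k)$ for every $k\geq1$.
\item[(iii)] With coefficients in $\F_p$, we have $\beta(\phi^p)\geq p\,\beta(\phi)$ for every $\phi\in\Ham(M)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is immediate from Theorem \ref{thm-decay}.

In (ii), the maps $\phi_{H_j}^k$ converge to $\phi_H^k$ in Hofer's metric, so each $\ell_i$ converges by (B2). These maps are also bounded in $C^{4n-1}$, so by Theorem \ref{thm-decay} the tails of the series $\sum_i\ell_i$ are uniformly small.

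For (iii), approximate a Hamiltonian generating $\phi$ by Hamiltonians with non-degenerate iterates, apply Theorem \ref{thm-smith}, and pass to the limit using (ii).
\end{proof}

\subsection{The phase spectrum under iteration}\label{subsec-phase}

We return to $M=\CP^n$. From now on Hamiltonians may be degenerate.

\begin{prop}\label{prop-prime}
Let $q$ be any prime, let $l$ be a multiple of $D$, and put $\phi=\phi_H$. Then
\[
\dist\big(\sigma(H^{(ql)}),\,q_*\sigma(H^{(l)})\big)\leq\beta(\phi^{ql})+q\,\beta(\phi^l).
\]
\end{prop}

The prime $q$ need not equal the characteristic $p$.

\begin{proof}
By (S1) and Corollary \ref{cor-beta}(ii), both sides are continuous in $H$ in the $C^\infty$-topology. So we may assume that $H^{(ql)}$ is non-degenerate. Denote the right side by $\eta$. We may also assume $\eta<1$, since the left side is at most $1/2$.

Put $\sigma_1=\sigma(H^{(ql)})$ and $\sigma_2=q_*\sigma(H^{(l)})$. Let $X\subset\R/\Z$ be the union of the following sets:
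\begin{itemize}
\item the supports of $\sigma_1$ and $\sigma_2$;
\item the projections of the intervals $[x,y]$, where $(x,y]$ is a finite bar of $H^{(ql)}$;
\item the projections of the intervals $[qx,qy]$, where $(x,y]$ is a finite bar of $H^{(l)}$.
\end{itemize}
Bars that differ by recapping have the same projection. So $X$ is a finite union of closed arcs and points, of total length at most $\eta$.

Let $J$ be a connected component of $X$. Each term $\pm(\delta_x-\delta_y)$ in \eqref{eq-nu} for $H^{(ql)}$ has both of its points in $J$, or neither. The same holds for the push-forwards of these terms for $H^{(l)}$. Hence
\[
\nu(H^{(ql)})(J)=\sigma_1(J),\qquad q_*\nu(H^{(l)})(J)=\sigma_2(J).
\]
By Lemma \ref{lma-dold}, $\sigma_1(J)\equiv\sigma_2(J)\pmod{q^{v+1}}$, where $q^v$ is the highest power of $q$ dividing $l$.

Since $D\mid l$, we have $q^{v+1}>n+1$. Both $\sigma_1(J)$ and $\sigma_2(J)$ are integers in $[0,n+1]$, so they are equal. We can therefore match the points of $\sigma_1$ with those of $\sigma_2$ inside each component of $X$, and each component has length at most $\eta$.
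\end{proof}

\begin{cor}\label{cor-iterate}
Let $F=H^{(D)}$ and $\psi=\phi_F$. Suppose that $\beta(\psi^j)\leq B$ for all divisors $j$ of $k$. Then
\[
\dist\big(\sigma(F^{(k)}),\,k_*\sigma(F)\big)\leq3(k-1)B .
\]
\end{cor}

\begin{proof}
The case $k=1$ is trivial. Otherwise write $k=qk'$ with $q$ prime. By Proposition \ref{prop-prime} with $l=Dk'$ and by induction, the distance is at most
\[
(1+q)B+q\cdot3(k'-1)B=(3k-2q+1)B\leq3(k-1)B .\qedhere
\]
\end{proof}

We now combine this with invariance under conjugation to obtain the main estimate.

\begin{prop}\label{prop-key}
Let $m\geq2$, and put $N=D(m^D-1)$. Let $\phi=\phi_H\in\Ham(\CP^n)$, and suppose that $\sigma(H^{(mD)})$ is a rotation of $\sigma(H^{(D)})$. Then
\[
\gamma(\phi^N)\leq12\,m^{D+1}\max_{1\leq j\leq m^D}\beta(\phi^{jD}).
\]
The hypothesis holds whenever $\phi^m$ is symplectically conjugate to $\phi$.
\end{prop}

\begin{proof}
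If $\phi^m$ is conjugate to $\phi$, then $\phi^{mD}$ is conjugate to $\phi^D$. So the last statement follows from (S1)--(S3).

Denote the maximum by $B$, and put $F=H^{(D)}$ and $L=m^D-1$. Adding a constant $t$ to $H$ rotates $\sigma(F)$ by $Dt$ and $\sigma(F^{(m)})$ by $mDt$. Since $m\neq1$, we can choose $t$ so that
\[
\sigma(F^{(m)})=\sigma(F)=\{s_0,\dots,s_n\}.
\]
By Corollary \ref{cor-iterate} with $k=m$, there is a permutation $\pi$ such that $\|ms_i-s_{\pi(i)}\|\leq3mB$ for all $i$. Iterating, we get
\[
\|m^js_i-s_{\pi^j(i)}\|\leq(1+m+\dots+m^{j-1})\,3mB\leq3m^{j+1}B .
\]
The order of a permutation of $n+1$ elements divides $D$. Taking $j=D$, we obtain $\|Ls_i\|\leq3m^{D+1}B$ for all $i$.

Now apply Corollary \ref{cor-iterate} with $k=L$. It shows that $\sigma(F^{(L)})$ lies within distance
\[
3LB+3m^{D+1}B\leq6m^{D+1}B
\]
of $0$. Since $F^{(L)}$ generates $\phi^N$, Lemma \ref{lma-arc} completes the proof.
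\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-main}}

Choose a prime $p$ dividing $m$. All invariants are taken with coefficients in $\F_p$.

\medskip\noindent{\sc Step 1: The tower of roots.}
Put $a_j=b^{-j}ab^j$ for $j\geq0$. These maps are Hamiltonian, and $a_{j+1}^m=a_j$. Hence $\rho(k/m^j)=a_j^k$ defines a homomorphism
\[
\rho:\Z[1/m]\to\Ham(\CP^n),\qquad\rho(1)=a,\qquad b\rho(t)b^{-1}=\rho(mt).
\]
We restrict it to the subgroup $\Z[1/p]\subset\Z[1/m]$, which is mapped into itself by multiplication by $m$.

\medskip\noindent{\sc Step 2: The roots have small spectral norm.}
Applying Corollary \ref{cor-beta}(iii) $j$ times gives
\[
\beta\big(\rho(kp^{-j})\big)\leq p^{-j}\beta(a^k),\qquad k\geq1,\ j\geq0 .
\]
The map $\phi=\rho(p^{-j})$ is conjugate to $\phi^m$ by $b$. So Proposition \ref{prop-key} yields
\begin{equation}\label{eq-small}
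\gamma\big(\rho(Np^{-j})\big)\leq Cp^{-j},\qquad C=12\,m^{D+1}\max_{1\leq i\leq m^D}\beta(a^{iD}).
\end{equation}
The constant $C$ does not depend on $j$, and it is finite by Corollary \ref{cor-beta}(i).

\medskip\noindent{\sc Step 3: Rescaling.}
For $t\in\Z[1/p]$ put $f(t)=\gamma(\rho(Nt))$. By (S4), the function $f$ is even and subadditive, and $f(mt)=f(t)$. Writing $t=kp^{-j}$ and using \eqref{eq-small}, we get $f(t)\leq C|t|$.

Fix $l\geq1$. For every $t\in\Z[1/p]$,
\[
f(1)\leq f(m^lt)+f(1-m^lt)=f(t)+f(1-m^lt)\leq C|t|+C|1-m^lt| .
\]
Since $\Z[1/p]$ is dense in $\R$, we may let $t\to m^{-l}$ and obtain $f(1)\leq Cm^{-l}$. As $l$ is arbitrary, $\gamma(a^N)=f(1)=0$. By (S4), $a^N=\id$. \qed

\subsection{Proof of Theorem \ref{thm-robust}}

The first half of the argument works on any monotone manifold.

\begin{thm}\label{thm-monotone}
Let $M$ be closed and monotone, and let $m>1$ be a power of a prime $p$. Suppose that $\phi\in\Ham(M)$ and that $g_i\phi g_i^{-1}\to\phi^m$ in Hofer's metric for some $g_i\in\Symp(M)$. Then, with coefficients in $\F_p$, we have $\beta(\phi^k)=0$ for all $k\geq1$.
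\end{thm}

\begin{proof}
Hofer's metric is bi-invariant, so $g_i\phi^kg_i^{-1}\to\phi^{mk}$. By (B2), $\ell_j(\phi^{mk})=\ell_j(\phi^k)$ for all $j$. Corollary \ref{cor-beta}(iii) then gives
\[
\beta(\phi^k)=\beta(\phi^{mk})\geq m\,\beta(\phi^k).
\]
Since $\beta(\phi^k)$ is finite, it is zero.
\end{proof}

Now let $M=\CP^n$ and $\phi=\phi_H$, and suppose that the infimum in Theorem \ref{thm-robust} is zero. Then $\phi^{mD}$ is a Hofer limit of conjugates of $\phi^D$. By (S1)--(S3), $\sigma(H^{(mD)})$ is a limit of rotations of $\sigma(H^{(D)})$. The circle is compact, so it is itself such a rotation. Proposition \ref{prop-key} and Theorem \ref{thm-monotone} give $\gamma(\phi^N)=0$. Hence $\phi$ has finite order, contrary to the hypothesis. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-arith}]
Let $u$ be the elementary matrix $1+E_{12}$, and let $\tau=\operatorname{diag}(m,m^{-1},1,\dots,1)$. There are $k,l\geq1$ with $u^k,\tau^l\in\Gamma$, and
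\[
\tau^lu^k\tau^{-l}=(u^k)^{m^{2l}} .
\]
By Theorem \ref{thm-main}, the kernel of the homomorphism contains a non-trivial power of $u$, and so it is infinite. The group $\Gamma$ is an irreducible lattice in $SL_r(\R)\times\prod_{q\mid m}SL_r(\Q_q)$, a product of total rank at least two. By Margulis' normal subgroup theorem \cite{Ma}, every infinite normal subgroup of $\Gamma$ has finite index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-trivial}]
In cases (i) and (ii), every proper normal subgroup of the abstract group $G$ is central. So it suffices to find a non-central element in the kernel.

In case (i), $u=1+E_{12}$ is conjugate to $u^4$, and no non-trivial power of $u$ is central. Theorem \ref{thm-main} applies.

In case (ii), the Lie algebra contains a copy of $\mathfrak{sl}_2(\R)$, and hence elements $X\neq0$ and $Y$ with $[Y,X]=X$. Then $\exp((\log2)Y)$ conjugates $u=\exp X$ to $u^2$. The operator $\operatorname{Ad}u$ is unipotent and non-trivial, so no non-trivial power of $u$ is central. Theorem \ref{thm-main} applies again.

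In case (iii), the image of each $a_i$ has finite order $n_i$ by Theorem \ref{thm-main}. We finish with Higman's argument \cite{Hi}. The relations show that $n_i$ divides $2^{n_{i+1}}-1$. Suppose that some $n_i>1$, and let $q$ be the smallest prime dividing one of these numbers, say $n_i$. The multiplicative order of $2$ modulo $q$ is greater than $1$ and divides both $n_{i+1}$ and $q-1$. So $n_{i+1}$ has a prime factor smaller than $q$, a contradiction.
\end{proof}

\section{Discussion}\label{sec-discussion}

\subsection{Other monotone manifolds}

Section \ref{subsec-finite} and Theorem \ref{thm-monotone} apply to all closed monotone manifolds. The projective space enters in two places. First, its homology lies in even degrees, so that $\sigma(H)$ is a positive measure. Second, and more seriously, Lemma \ref{lma-arc} recovers smallness of the spectral norm from actions modulo periods. This step fails in general.

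\begin{example}
Let $X$ be a monotone manifold with $[\om]=c_1$ and minimal Chern number $1$, and give $\CP^1$ area $2$. Then $\CP^1\times X$ is monotone, and its group of periods is $\Z$. The half-turn of the first factor has two fixed components, whose actions differ by $1$. So all of its actions coincide in $\R/\Z$, although it is not the identity.
\end{example}

In this example the square of the map is the identity, so it does not contradict the analogue of Theorem \ref{thm-main}.

\begin{problem}
Is there a closed symplectic manifold with a Hamiltonian diffeomorphism of infinite order which is symplectically conjugate to its square?
\end{problem}

\subsection{Groups without divisible elements}

The proof of Theorem \ref{thm-main} needs roots of unbounded order, because they are what makes total persistence small. It covers the relation $ba^kb^{-1}=a^l$ when $k$ divides $l$ and $|l|>|k|$, by applying the theorem to $a^k$. It does not cover $ba^2b^{-1}=a^3$. Nor does it cover $SL_r(\Z)$, whose unipotent elements are distorted but are not conjugate to their proper powers.

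\begin{problem}
Does every homomorphism $SL_3(\Z)\to\Ham(\CP^n)$ have finite image, for every $n$? Does $BS(2,3)$ embed into $\Ham(\CP^n)$ for some $n$?
\end{problem}

\end{document}
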